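\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tors}{{\text{\rm tors}}}
\newcommand{\triv}{{\text{\rm $\Gamma$-triv}}}
\newcommand{\Triv}{{\text{\rm triv}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Rational points on twists of arbitrary rank]%
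      {A subexponential bound for rational points\\ on twists of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve of genus $g\ge2$ over a number field. We show that for
each $r\ge1$, all but finitely many twists of $C$ of Mordell--Weil rank $r$
have at most $c\exp(\gamma\sqrt r\,\log^3 2r)$ rational points, where $c$
depends on $C$ and $\gamma$ is absolute. For $r<g$, we also remove the
correction term for non-torsion fixed points from Stoll's bound.

Vojta's method reduces the problem to counting maps from a variety onto $C$.
We count these using jet differentials and the Hodge index theorem.
\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth projective curve $C$ of genus $g\ge2$ over a number field
$K$, with Jacobian $J$. A rational divisor class $\CD$ of degree $d>0$ gives
a map
\[ \phi:C\longrightarrow J,\qquad P\longmapsto[dP]-\CD . \]
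In this introduction $\CD$ is the canonical class. How many rational points
of a twist of $C$ can map into a group of rank $r$? Stoll~\cite{Sto06} gave
a bound for $r<g$, valid for all but finitely many twists. We sharpen his
bound and prove one for every rank.

We begin with hyperelliptic curves.

\begin{Theorem}\label{ThmHyp}
Let $C:y^2=f(x)$ have genus at least $2$ over $\Q$. There is $c>0$ such that
for each $n\ge16$ and all but finitely many squarefree integers $D$, any $n$
rational non-Weierstrass points on $Dy^2=f(x)$ generate a group of rank at
least $c\,(\log n)^2/(\log\log n)^6$.
\end{Theorem}

The lower bounds in \cite{Sto06} stop at rank $g$, and the general results
recalled below give a constant times $\log n$.

For an arbitrary curve $C'$, write $C'_\Triv$ for the set of points with
nontrivial stabilizer in the geometric automorphism group, and $C'_\tors$
for the set of points with torsion image under $\phi$. The function $f_C$ of
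\cite{Sto06} is recalled in Section~\ref{SectGeom}; it satisfies
$r\le f_C(r)\le2r$ for $r<g$.

\begin{Theorem}\label{ThmTwists}
There are an absolute constant $\gamma$ and a constant $c=c(C)$ with the
following property. Given $r$, all but finitely many twists $C'/K$ of $C$ of
Mordell--Weil rank $r$ satisfy
\begin{align}
\#C'(K)&\le f_C(r)+\#C'_\Triv(K) &&\text{if $r<g$,}\label{EqSmall}\\
\#C'(K)&\le c\exp\bigl(\gamma\sqrt r\,\log^3 2r\bigr)
   &&\text{if $r\ge1$.}\label{EqAll}
\end{align}
\end{Theorem}

In \cite[Thm.~1.4]{Sto06}, the right side of \eqref{EqSmall} has the further
term $\#(C'_\Triv\setminus(C'_\Triv(K)\cup C'_\tors))$, and ranks $r\ge g$
are not treated. The later uniform bounds from the Chabauty--Coleman method
\cite{Sto19,KRZB16} require $r\le g-3$.

For unrestricted rank, the bounds we know of in the literature are
exponential. Silverman~\cite{Sil93} obtained $c\,7^r$ for twists.
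Dimitrov--Gao--Habegger~\cite{DGH21} and K\"uhne~\cite{Kuh21} obtained
$c(g)^{r+1}$ for all curves, and Yu--Yuan--Zhou~\cite{YYZ26} proved the bound
\[ 10^{13}g^8\min\Bigl\{1+\frac5{4\sqrt g},\,1+\frac{3\log g}g\Bigr\}^r . \]
Assuming a case of the Bloch--Kato conjectures, Dogra~\cite{Dog22} showed
that $n$-tuples of rank $r$ in a family of twists over $\Q$ are not Zariski
dense once $n>r^{O(\log r)}$. This does not bound the number of points.

Our result has two limitations. The exceptional set depends on $r$ and,
unlike Stoll's, is not made explicit, whereas the exponential bounds have no
exceptions. Also, one would like a bound linear in $r$ for all ranks, and we
neither prove nor disprove one. For subgroups of the Mordell--Weil group, the
particular bound $2r$ already fails at $r=g$; see Remark~\ref{RemSharp}.

The proof starts from infinitely many twists with $n$ points each and takes
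the Zariski closure $Y\subset C^n$ of the resulting tuples. We have to count
the projections $Y\to C$. Algebraically dependent projections factor through
a curve, which by Faltings' theorem has a quotient of genus at most one. This
leads to a polynomial bound for their number. The main step is a bound
$\exp(O(\sqrt r\log^3 2r))$ for pairwise independent projections.

Section~\ref{SectGeom} contains the two geometric statements, and
Section~\ref{SectMain} the main theorem, from which we deduce the results
above. We then develop the height estimates and count pencils, before
finishing the proof in Section~\ref{SectProof}.

\section{Notation}

Fix an algebraic closure $\bar K\subset\C$ and an embedding $C\subset J$ over
$\bar K$, so that $\phi(P)-dP$ is constant. Fix a symmetric very ample bundle
$\CL$ on $J$ that gives a projectively normal embedding. Its canonical height
is written $\|P\|^2$.

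For $c\in\R^n$, pull back the invariant K\"ahler form of $\CL$ under the map
$(v_i)\mapsto\sum c_iv_i$ of Lie algebras. This gives a semipositive form
$L_c$ on $J^n$. It depends quadratically on $c$, so it represents a nef real
divisor class with canonical height $\|\sum c_iP_i\|^2$. For a real matrix
$\Lambda$, let $L_\Lambda$ be the sum of $L_c$ over the rows $c$ of
$\Lambda$.

A sequence in an irreducible variety is \emph{generic} if every proper closed
subset contains only finitely many of its terms. Any sequence in
$C^n(\bar K)$ has a subsequence that is generic in some subvariety. Along a
generic sequence, the height of a big real divisor is at least a positive
multiple of an ample height, up to $O(1)$.

For a map $T$ of Hermitian spaces, $\|T\|$ is the operator norm and $\|T\|_2$
is the Hilbert--Schmidt norm.

\section{Some Geometry}\label{SectGeom}

For an effective divisor $D$ on $C$, let $\Omega(D)$ be the space of regular
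differentials vanishing on $D$. As in \cite[\S3]{Sto06}, $f_C(r)$ is the
largest degree of such a divisor with $\dim\Omega(D)\ge g-r$.

Our first result uses the jet differentials of Green and
Griffiths~\cite{GG80}. Counting the solutions of a differential equation by
their initial values, as we do below, also occurs in list decoding
\cite{Kop15}, \cite[\S5.3]{Jer26}.

\begin{Proposition}\label{PropCurves}
Let a subgroup $\Gamma_0\subset\Aut(C_\C)$ act faithfully on a smooth
projective complex curve $Y$, with quotient $B$ of genus at most $1$. Let $X$
be a set of nonconstant equivariant maps $f:Y\to C$ such that the maps $f^*$
on regular differentials span a space of dimension at most $r$. Then
$\#X\le c(C)\,r^{\gamma_0}$, where $\gamma_0$ is absolute.
\end{Proposition}

\begin{proof}
Implied constants may depend on $C$. Let $b$ be the number of branch points
of $Y\to B$. The number of nonconstant maps $Y\to C$ is bounded in terms of
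the genus of $Y$ \cite{Kan86}, so we may assume that $b$ is large.

Let $S\to B$ be the relatively minimal model of $(Y\times C)/\Gamma_0\to B$.
Each $f\in X$ gives a section. The fibers over the branch points have
nontrivial monodromy on $H^1$ and so are singular. Hence
\[ e:=c_2(S)-4(g-1)(g(B)-1)\ge b . \]
Noether's formula reads $12\chi=K_{S/B}^2+e$, where $\chi$ is the degree of
the Hodge bundle. Xiao's inequality $K_{S/B}^2\ge(4-4/g)\chi$ \cite{Xia87}
then gives $c_1^2(S)\ge e/5-8g$, while $c_2(S)\le e$. For large $b$, the
surface $S$ is therefore of general type, and its minimal model $S_0$ has
$c_1^2\ge b/6$ and $c_2\le6c_1^2$.

Let $E_{k,m}$ be the bundle of jet differentials of order $k$ and weight $m$.
Its graded pieces are the bundles $\bigotimes_j\operatorname{Sym}^{l_j}\Omega^1$
with $\sum_{j\le k} jl_j=m$. By Riemann--Roch,
$\chi(S_0,E_{k,m})=\lambda c_1^2-\mu c_2$, where $\lambda$ and $\mu$ depend
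only on $k$ and $m$. As $m\to\infty$ they become positive, and
\[ \lambda/\mu\longrightarrow
   \sum_{i\le j\le k}\frac1{ij}\Bigm/\sum_{i\le k}\frac1{i^2} \]
\cite[\S1]{GG80}. This limit is unbounded in $k$, so we can fix absolute $k$
and $m>2k$ with $\lambda>6\mu>0$. Bogomolov's vanishing theorem
$H^0(S_0,T^{\otimes l}\otimes K_{S_0})=0$ for $l>2$ \cite{Bog79} and Serre
duality give $H^2(S_0,E_{k,m})=0$. Thus $h^0(S,E_{k,m})\gg b$.

The restriction of $E_{k,m}$ to a smooth fiber has a space of sections of
dimension $O(1)$. So some nonzero section $Q$ on $S$ vanishes along that
fiber. Its pullback by any section of $S\to B$ is zero, being a section of a
bundle filtered by line bundles of negative degree.

Over a small general disk $\Delta\subset Y$ with coordinate $t$, the surface
is $\Delta\times C$. Evaluate $Q$ on arcs $s\mapsto(t(s),f(t(s)))$, and take
a nonzero coefficient with respect to the derivatives of $t(s)$. This gives a
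differential equation satisfied by all $f\in X$. Its left side is a
holomorphic function of $t$ with values in the fixed finite-dimensional space
$\bigoplus_{j\le m}H^0(C,E_{k,j})$. Choose independent regular differentials
$\omega_1,\omega_2$ on $C$ and put $x=\omega_2/\omega_1$. Taking the norm
from $\C(C)$ to $\C(x)$ and clearing denominators, we get a nonzero
polynomial $G(x,x',\dots,x^{(k)})$ of degree $O(1)$, with holomorphic
coefficients, that vanishes on $x\circ f$ for all $f\in X$.

For each $f$, choose a nonzero iterated partial derivative $G_1$ of $G$ of
least degree among those vanishing on $x\circ f$. There are $O(1)$ choices,
so we may assume that $G_1$ is the same for all $f$. If $x^{(l)}$ is its
highest variable, then $G_2=\partial G_1/\partial x^{(l)}$ does not vanish
identically on any $x\circ f$. Differentiating $G_1=0$ expresses $x^{(j)}$,
for $j>l$, as a polynomial of degree $O(j)$ in $x,\dots,x^{(l)}$, divided by
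$G_2^{2j}$.

Let $W$ be the span of the pairs $(f^*\omega_1,f^*\omega_2)$. The first $r$
Taylor coefficients at a general point of $\Delta$ embed $W$ in $\C^{2r}$. By
the preceding paragraph, our pairs lie in the image of a morphism $\psi$ from
an open subset of $C\times\mathbb A^l$ to $\C^{2r}$, given by rational
functions with numerators and a common denominator of degree $O(r^2)$.

Let $R(x,y)=0$ be the irreducible relation between $x$ and $y=dx/\omega_1$,
and let $C_1$ be its smooth model. Both $\omega_i$ descend to $C_1$, so
$g(C_1)\ge2$. After clearing denominators, the condition
$R(\beta/\alpha,d(\beta/\alpha)/\alpha)=0$ on $(\alpha,\beta)\in W$ is a
system of equations of degree $O(1)$. Its solutions with $\alpha,\beta$
independent correspond to the finitely many nonconstant maps $Y\to C_1$. Our
pairs are thus isolated solutions, and each is the image of a component of
the preimage of the solution set under $\psi$. By B\'ezout's theorem there
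are $O(r^{2k+2})$ such components. Finally, a pair comes from at most
$\deg(C/C_1)$ maps.
\end{proof}

The second result is an abstract form of a statement about fibrations. A
\emph{Hodge datum} consists of a finite-dimensional complex vector space $V$,
a real vector space $N$ with a symmetric form of signature $(1,\dim N-1)$,
extended bilinearly to $N_\C$, and a Hermitian map
$[\,\cdot\,,\cdot\,]:V\times V\to N_\C$. We require that
$\theta(a):=[a,a]\ne0$ for $a\ne0$, and that
\begin{equation}\label{EqDatum}
 [a,c]\cdot[b,d]=\sum_\pi\pi(a,b)\,\overline{\pi(c,d)}
\end{equation}
for a finite family of alternating forms $\pi$ on $V$ of rank at most $2$.
A \emph{pencil} is a pair $(\alpha,\beta)$ with
$\theta(\alpha)=\theta(\beta)\ne0$ and $[\alpha,\beta]=0$. Its \emph{fiber
class} is $\theta(\alpha)$.

The model is $V=H^{1,0}$ and $N=H^{1,1}_\R$ of a projective surface, with
$[a,b]$ the class of $i\,a\wedge\bar b$. Pulling back two orthonormal
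differentials under a map onto a curve gives a pencil.

\begin{Theorem}\label{ThmPencils}
Let $q\ge2$. Suppose that a Hodge datum has a subspace $V_0\subset V$ of
codimension at most $q$ with $\theta(v)\cdot\theta(v')=0$ for all
$v,v'\in V_0$. Then the fiber classes lie on at most
$\exp(\gamma_1\sqrt q\,\log^3q)$ lines, where $\gamma_1$ is absolute.
\end{Theorem}

This is proved in Section~\ref{SectPencils}.

\section{The main result}\label{SectMain}

Let $\Gamma\subset\Aut_{\bar K}(C)$ be a subgroup defined over $K$, and
assume that $\CD$ is invariant under $\Gamma$. A class
$\xi\in H^1(K,\Gamma)$ gives a twist $C_\xi$ and a map
$\phi_\xi:C_\xi\to J_\xi$. Let $C_\xi^\triv$ be the finite set of points with
nontrivial stabilizer in $\Gamma$. The following should be compared with
\cite[Thm.~5.1]{Sto06}.

\begin{Theorem}\label{ThmMain}
There are an absolute constant $\gamma$ and a constant $c=c(C)$ such that for
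every $r\ge0$ the following holds for all but finitely many
$\xi\in H^1(K,\Gamma)$. If $G\subset J_\xi(K)$ is a subgroup of rank $r$ and
$T=\{P\in C_\xi(K)\mid\phi_\xi(P)\in G\}$, then
\begin{enumerate}
\item $\#(T\setminus C_\xi^\triv)\le f_C(r)$ if $r<g$;
\item $\#(T\setminus C_\xi^\triv)\le c\exp(\gamma\sqrt r\,\log^3 2r)$ if
$r\ge1$.
\end{enumerate}
\end{Theorem}

Part (1) rests on a statement about arbitrary algebraic points.

\begin{Theorem}\label{ThmIndep}
There is $h_0$ such that whenever $P_1,\dots,P_n\in C(\bar K)$ are distinct
points with $\|P_i\|\ge h_0$ and $\dim\Omega(\sum P_i)=g-n$, the points
$\phi(P_i)$ are linearly independent.
\end{Theorem}

Theorem~\ref{ThmTwists} is the case $\Gamma=\Aut_{\bar K}(C)$, $G=J_\xi(K)$
of Theorem~\ref{ThmMain}. For Theorem~\ref{ThmHyp}, let $\Gamma$ be generated
by the hyperelliptic involution, and discard the exceptions for all $r\le n$.
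The rank $r$ generated by the points is positive by (1), and
$\log n\ll\sqrt r\log^32r$ by (2). This gives the stated lower bound.

\begin{Remark}\label{RemSharp}
The bound $2r$ implied by (1) is false for $r=g$. Take $C:y^2=x^{2g+2}+1$
over $K=\Q(\zeta)$, with $\zeta$ of order $g+1$. For a positive integer $t$,
the quadratic twist by $t^{2g+2}+1$ has the $2g+2$ points $(\zeta^jt,\pm1)$.
For either sign they form a fiber of the quotient map by $x\mapsto\zeta x$,
whose target has genus $0$. The two fibers are linearly equivalent and are
exchanged by the hyperelliptic involution. So $\sum_j\phi(\zeta^jt,1)$ is
torsion, and the points generate a group of rank at most $g$. Infinitely many
twists arise, by Faltings' theorem.
\end{Remark}

\section{Vojta's method}

We use R\'emond's generalized Vojta inequality~\cite{Rem05}, as extended to
different factors by Ange and Dill. The following is a special case of
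\cite[Thm.~1.1]{Dil20}.

\begin{Theorem}\label{ThmDill}
Let $m\ge2$, and let $X_1,\dots,X_m$ be irreducible varieties of positive
dimension over $\bar K$, each with a fixed closed embedding in a projective
space. Given positive integers $t_1,t_2,M$ and real numbers $\delta,\eps>0$,
there is $c>0$ with the following property. Let $x\in\prod X_j(\bar K)$, let
$a\in\Z_{>0}^m$, put $\CN_a=\mathcal O(a_1,\dots,a_m)$, and let $\CM$ be a
nef line bundle on $\prod X_j$. Assume:
\begin{enumerate}
\item[(i)] $\CN_a^{t_1}\otimes\CM^{-1}$ is generated by a family $Z$ of $M$
sections. It has an injection into $\CN_a^{t_2}$ that is an isomorphism near
$x$ and turns $Z$ into polynomials of multidegree $t_2a$, whose coefficients
have joint height at most $\delta\sum a_j$.
\item[(ii)] $\CM^{\dim Y}\cdot Y\ge\eps\prod a_j^{\dim Y_j}$ for every
product $Y=\prod Y_j$ of irreducible subvarieties with $x\in Y$.
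\item[(iii)] $a_j\ge c\,a_{j+1}$ for $j<m$, and $h(x_j)\ge c$ for all $j$.
\end{enumerate}
Then $t_1\sum a_jh(x_j)-h(Z(x))\ge c^{-1}\sum a_jh(x_j)$.
\end{Theorem}

Consider a sequence of tuples $P=(P_1,\dots,P_n)\in C^n(\bar K)$ in which
every $\|P_i\|$ tends to infinity. We suppress the index of the sequence.
After passing to a subsequence, all ratios $\|P_i\|/\|P_{i'}\|$ converge in
$[0,\infty]$, and the Gram matrix of the vectors $P_i/\|P_i\|$ converges to
that of unit vectors $u_1,\dots,u_n$. We then call the sequence
\emph{prepared}. Two indices have the same \emph{level} if their ratio has a
finite nonzero limit. If the $\phi(P_i)$ always generate a group of rank at
most $r$, then the $u_i$ span a space of dimension at most $r$. The passage
to real limits of relations is modeled on Habegger's work~\cite{Hab09}.

\begin{Proposition}\label{PropVojta}
For a prepared sequence, let $\Lambda$ be a real matrix whose rows are linear
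relations among the $u_i$. Then neither of the following holds.
\begin{enumerate}
\item[(a)] $L_\Lambda$ is definite on the tangent space of $C^n$ at every
term of the sequence.
\item[(b)] Each level has one element, and $L_\Lambda$ is definite on some
tangent space of $C^n$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Assume (a) or (b). Let $I_1,\dots,I_m$ be the levels in increasing order, let
$j(i)$ be the level of $i$, and let $N_j$ be the norm of a chosen coordinate
in $I_j$. Rescaling columns affects neither (a) nor (b). So we may replace
$\Lambda$ by a matrix with entries in $[-1,1]$ such that
\begin{equation}\label{EqApprox}
 \Bigl\|\sum_i\Lambda_{li}P_i/N_{j(i)}\Bigr\|\longrightarrow0
 \quad\text{for every row $l$.}
\end{equation}

We claim that $L_{\Lambda'}^{\dim Y}\cdot Y\ge\eps>0$, uniformly for
$\Lambda'$ near $\Lambda$ and for products $Y$ of subvarieties
$Y_j\subset C^{I_j}$ through a term of the sequence. In case (b), $Y$ is a
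coordinate subproduct $C^I\times\{\text{point}\}$. The intersection number
depends only on $I$ and $\Lambda'$, and it is positive at $\Lambda$.

In case (a), every subvariety through a term has positive $L_\Lambda$-volume.
The augmented base locus of a nef real divisor is the union of the
subvarieties of volume zero \cite{Bir17}. Hence there is an ample real
divisor $A$ such that $L_\Lambda-2A$ is rational and its stable base locus
contains no term. For $\Lambda'$ near $\Lambda$, the class $L_{\Lambda'}-A$
is the sum of an ample class and an effective divisor not containing $Y$.
Thus $L_{\Lambda'}^{\dim Y}\cdot Y\ge A^{\dim Y}\cdot Y$, which proves the
claim. Moreover $h_{L_\Lambda}\ge2h_A-O(1)$ on the sequence, and this
contradicts \eqref{EqApprox} if $m=1$. Case (b) with $m=1$ is trivial, so let
$m\ge2$.

We apply Theorem~\ref{ThmDill} to $X_j=C^{I_j}$, with the Segre embeddings
defined by $\CL$. Put
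\[ s_j=\lceil N_m^2/N_j\rceil,\qquad a_j=s_j^2,\qquad
   b_{li}=\lfloor s_{j(i)}\Lambda_{li}\rfloor, \]
and let $\beta_l(P)=\sum_ib_{li}P_i$ and $\CM=\bigotimes_l\beta_l^*\CL$. The
matrices $\Lambda'=(b_{li}/s_{j(i)})$ tend to $\Lambda$. Scaling the tangent
space of $Y_j$ by $s_j$ shows that
$\CM^{\dim Y}\cdot Y=(L_{\Lambda'}^{\dim Y}\cdot Y)\prod a_j^{\dim Y_j}$. So
(ii) and (iii) eventually hold.

For (i), let $t_1$ be $2^n$ times the number of rows. For
$\sigma\in\{\pm1\}^n$ put $\beta_{l,\sigma}(P)=\sum\sigma_ib_{li}P_i$. The
parallelogram law gives
\[ \CN_a^{t_1}\cong\bigotimes_{l,\sigma}\beta_{l,\sigma}^*\CL\otimes
   \bigotimes_i\operatorname{pr}_i^*\CL^{e_i},\qquad
   e_i=2^n\sum_l(a_{j(i)}-b_{li}^2)\ge0 . \]
Remove the factors that make up $\CM$. Let $Z$ consist of the products of one
pulled-back coordinate for each remaining $\beta_{l,\sigma}$ and one $e_i$th
power of a coordinate for each $i$. Their number is fixed.

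Near any point, addition on $J$ is given by forms of bidegree $(2,2)$ from a
fixed finite list, and inversion is linear. Induction using
$b=\lfloor b/2\rfloor+\lceil b/2\rceil$ shows that near any point,
multiplication by $b$ is given by forms of degree and height $O(1+b^2)$.
Insert these formulas in $Z$, and adjust the degrees by powers of coordinates
that do not vanish at $P$. This gives (i) with fixed $t_2$ and $\delta$.

The left side of the conclusion of Theorem~\ref{ThmDill} is
$\sum_l\|\beta_l(P)\|^2+O(a_1)$, which is $o(N_m^4)$ by \eqref{EqApprox}. The
right side is $\gg N_m^4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmIndep}]
Otherwise there is a prepared sequence of counterexamples with fixed
$n\le g$, and hence a nontrivial relation $\sum c_iu_i=0$. Drop the
coordinates with $c_i=0$. The hypothesis on $\Omega$ says that the tangent
lines to $C$ at the $P_i$ are independent in the Lie algebra of $J$. So $L_c$
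satisfies (a), which is impossible.
\end{proof}

\begin{Corollary}\label{CorLevels}
If the $u_i$ span a space of dimension at most $r$, then there are at most
$r(r+1)/2$ levels.
\end{Corollary}

\begin{proof}
Keep one index from each level, and repeatedly remove a maximal independent
subset of the remaining $u_i$. If there are more than $r(r+1)/2$ indices, two
successive subsets $I',I''$ are bases of the same nonzero space. Keep only
these indices, and let the rows of $\Lambda$ be a basis of the relations. The
columns indexed by $I'$ are independent, and so are those indexed by $I''$.
Choose $Q',Q''\in C$ with different tangent directions in $J$. Then
$L_\Lambda$ is definite at the point with coordinates $Q'$ on $I'$ and $Q''$
on $I''$. This is case (b).
\end{proof}

\section{Counting pencils}\label{SectPencils}

We now prove Theorem~\ref{ThmPencils}. Write $a\wedge b$ for the vector
$(\pi(a,b))_\pi$. Then \eqref{EqDatum} gives
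\begin{equation}\label{EqSwap}
 \langle a\wedge b,c\wedge d\rangle=[a,c]\cdot[b,d]=-[a,d]\cdot[b,c] .
\end{equation}
In particular, the $\theta(a)$ lie in one half of the null cone, and
$\alpha\wedge\beta=0$ for a pencil.

Choose $H$ inside that half of the cone with $H^2=1$. Then
$\langle a,b\rangle=[a,b]\cdot H$ is an inner product on $V$, and $H^\perp$
is Euclidean for the negative of the form. Write
$[a,b]=\langle a,b\rangle H+p(a,b)$. The vector $p(a)=p(a,a)/|a|^2$ in
$H^\perp$ has length one, and
\begin{equation}\label{EqDist}
 |a\wedge b|^2=\theta(a)\cdot\theta(b)
 =\tfrac12|a|^2|b|^2|p(a)-p(b)|^2\le2|a|^2|b|^2 .
\end{equation}
We scale each pencil $x=(\alpha_x,\beta_x)$ to be orthonormal, and put
$F_x=\theta(\alpha_x)$ and $p_x=p(\alpha_x)$. We have to count the points
$p_x$.

Let $V_1=V_0^\perp$, and let $\Pi_0,\Pi_1$ be the projections onto $V_0,V_1$.
Suppose that $V_0\ne0$. Orthogonal null vectors are proportional, so
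$[v,v']=\langle v,v'\rangle F_0$ on $V_0$ for one null vector $F_0$. For
orthonormal $v_j\in V_0$ and arbitrary $u_j\in V$ we get
\begin{equation}\label{EqVzero}
 \Bigl|\sum v_j\wedge u_j\Bigr|^2=\sum F_0\cdot\theta(u_j)\le2\sum|u_j|^2 .
\end{equation}

We may assume that $\dim V\le q^3$. To see this, enlarge $V_0$ to the kernel
of the form $F_0\cdot[\,\cdot\,,\cdot\,]$. Then $\wedge$ is injective on
$V_0\otimes V_1$ by \eqref{EqVzero}. Decompose a pencil along
$V_0\oplus V_1$. The equation $\alpha\wedge\beta=0$ places
$\alpha_0\otimes\beta_1-\beta_0\otimes\alpha_1$ in a fixed space of dimension
at most $\binom q2$. Unless the fiber class is proportional to $F_0$, the
vectors $\alpha_1,\beta_1$ are independent, being orthogonal and of positive
length for $F_0\cdot[\,\cdot\,,\cdot\,]$. So $\alpha_0$ and $\beta_0$ lie in
a fixed subspace of dimension at most $q\binom q2$. Replacing $V_0$ by this
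subspace loses at most one of the points $p_x$.

The next lemma is where we use that the forms $\pi$ have rank at most two.

\begin{Lemma}\label{LemmaHS}
For positive semidefinite operators $W_1,\dots,W_4$ and an orthonormal basis
$(e_i)$ of $V$, we have
\[ \sum_{i,j,k,l}\bigl|\langle W_1^{1/2}e_i\wedge W_2^{1/2}e_j,\,
   W_3^{1/2}e_k\wedge W_4^{1/2}e_l\rangle\bigr|^2\le8\prod_{s=1}^4\|W_s\|_2 . \]
\end{Lemma}

\begin{proof}
The operator $\rho=\wedge^*\wedge$ on $V\otimes V$ equals $\sum t_\pi t_\pi^*$,
where the tensors $t_\pi$ have rank at most two. For any tensor $t$ of rank
at most two, its singular value decomposition and \eqref{EqDist} give
$|{\wedge}t|\le2|t|$. Put $U=W_1\otimes W_2$ and $U'=W_3\otimes W_4$; these
operators do not increase the rank of a tensor. The sum in question is
\[ \tr(\rho U\rho U')=\sum_\pi\langle\rho U't_\pi,Ut_\pi\rangle
   \le4\sum_\pi|Ut_\pi||U't_\pi|\le4\sqrt{\tr(\rho U^2)\tr(\rho U'^2)} . \]
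Finally, $\tr(\rho U^2)\le2\|W_1\|_2^2\|W_2\|_2^2$ by \eqref{EqDist}, and
likewise for $U'$.
\end{proof}

We first count at a single scale.

\begin{Proposition}\label{PropNet}
Let $0<\eps<1$. For any choice of $H$, a set $X$ of pencils whose points
$p_x$ have mutual distances at least $\eps$ satisfies
$\log\#X=O_\eps(\sqrt q\log^2q)$.
\end{Proposition}

Put $\eta=(\eps/100)^2$ and $s=\sqrt q/\eta$. Define a Hermitian operator
$Q_x$ by $\langle Q_xa,a\rangle=F_x\cdot\theta(a)$, and let $V_x$ be the sum
of its eigenspaces with eigenvalue at most $\eta$. The proposition follows
from the next two lemmas, in which implied constants may depend on $\eps$.
Their proofs borrow two ideas from quantum information theory: entropy
increments of tensor powers, as in Brand\~ao--Harrow~\cite{BH13}, and
reweighting, as in Barak--Kothari--Steurer~\cite{BKS17}, where a threshold of
order $\sqrt q$ also appears.

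\begin{Lemma}
Proposition~\ref{PropNet} holds if $\dim V_x\le s$ for all $x\in X$.
\end{Lemma}

\begin{proof}
Let $E=V\oplus V$, and consider the unit vectors
$z_y=(\alpha_y,\beta_y)/\sqrt2$ for $y\in X$. Fix $x=(\alpha,\beta)\in X$ and
put $D(a,b)=\alpha\wedge b+a\wedge\beta$. Since $[\alpha,\beta]=0$,
\eqref{EqSwap} gives $D^*D=Q_x\oplus Q_x$. Let $\Pi$ be the projection onto
$V_x\oplus V_x$. If $z_y$ is a multiple of $z_x+w$, with $w=(a,b)\perp z_x$,
then $\alpha_y\wedge\beta_y=0$ says that $Dw=-\sqrt2\,a\wedge b$. Hence
\begin{equation}\label{EqFix}
 w=\Pi w+B(w\otimes w),
\end{equation}
where
\[ B\bigl((a,b)\otimes(a',b')\bigr)
   =-\sqrt2\,(D^*D)^{-1}(1-\Pi)D^*(a\wedge b') . \]
The inverse is taken on the image of $1-\Pi$, where it has norm at most
$1/\eta$. By \eqref{EqDist}, $|B(w\otimes w')|=O(|w||w'|)$.

We need a second bound for $B$. For an operator $M\ge0$ define
\[ \|M\|_*=\inf\{\|M'\|_2+t\sqrt q\mid M\le M'+t,\ M'\ge0,\ t\ge0\} . \]
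This is monotone and subadditive, it dominates $\|M\|$, and it satisfies
$\|TMT^*\|_*\le\|T\|^2\|M\|_*$. We claim that
\begin{equation}\label{EqStar}
 \|B(M_1\otimes M_2)B^*\|_*=O(\|M_1\|_*\|M_2\|_*) .
\end{equation}
Define $B_\alpha:V\otimes V\to V$ by
$\langle B_\alpha u,c\rangle=\langle{\wedge}u,\alpha\wedge c\rangle$. Up to
maps of norm $O(1)$ on each input and on the output, $B$ is the sum of
$B_\alpha$ and $B_\beta$. So it suffices to treat $B_\alpha$.
Lemma~\ref{LemmaHS}, with $W_3=\alpha\alpha^*$ and arbitrary $W_4$, gives
\[ \|B_\alpha(W_1\otimes W_2)B_\alpha^*\|_2\le8\|W_1\|_2\|W_2\|_2 . \]
By \eqref{EqVzero}, $B_\alpha$ has norm at most $2$ on $V_0\otimes V$ and on
$V\otimes V_0$. Now write $M_i'+t_i=(M_i'+t_i\Pi_1)+t_i\Pi_0$, note that
$\|\Pi_1\|_2\le\sqrt q$, and expand the tensor product. Apply the first bound
to the term without $\Pi_0$ and the second bound to the other three terms.
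This proves \eqref{EqStar}.

Put $\ell=\lceil\log q\rceil+1$. Starting from $w$, repeatedly substitute
\eqref{EqFix} for the leftmost $w$ that is not yet of the form $\Pi w$. Stop
expanding a term when it has no such $w$ or has degree $\ell$. We obtain
\[ w=\sum_{j=1}^\ell T_j(w^{\otimes j}), \]
where $T_j$ is independent of $y$ and is a sum of at most $4^j$ composites of
$j-1$ copies of $B$. For $j<\ell$, all inputs pass through $\Pi$, which has
rank at most $2s$. Summing over a product basis gives $\|T_j\|_2^2=O(s)^j$.
For a composite $T$ of degree $\ell$, induction with \eqref{EqStar} gives
$\|TT^*\|_*=O(\sqrt q)^\ell$, and so $\|T\|_2^2\le2q^3\,O(\sqrt q)^\ell$.
Since $q^3\le e^{3\ell}$, there is $\kappa=\kappa(\eps)\ge1$ with
$\|T_j\|_2^2\le(\kappa\sqrt q)^j$ for all $j\le\ell$.

Let $k\ge k_0=\lceil2\kappa\ell\sqrt q\rceil$. For each set of $j$ factors of
$E^{\otimes k}$, apply $T_j$ to the $z_x^\perp$-components of these factors
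and $\langle\,\cdot\,,z_x\rangle$ to the others. These maps are supported on
mutually orthogonal subspaces. Average over the sets of size $j$ and sum over
$j$. The resulting map $T:E^{\otimes k}\to z_x^\perp$ satisfies
\[ \|T\|_2^2\le\sum_{j=1}^\ell(\kappa\sqrt q)^j\Big/\binom kj
   \le\sum_{j=1}^\ell\Bigl(\frac{j\kappa\sqrt q}k\Bigr)^j
   \le\frac{4\kappa\sqrt q}k . \]
For every $y\in X$, it sends $z_y^{\otimes k}$ to the $z_x^\perp$-component
of $\langle z_y,z_x\rangle^{k-1}z_y$. This includes the case $z_y\perp z_x$,
since $k>\ell$.

Let $\Pi^{(k)}$ be the projection onto the span of the $z_y^{\otimes k}$, and
let $R_x:E^{\otimes k}\to E$ be contraction with $z_x$ in the first $k-1$
factors. The $z_x^\perp$-component of $R_x\Pi^{(k)}$ is $T\Pi^{(k)}$.
Therefore
\begin{equation}\label{EqLocal}
 \tr\bigl(\Pi^{(k)}((z_xz_x^*)^{\otimes(k-1)}\otimes1)\bigr)
 =\|R_x\Pi^{(k)}\|_2^2\le1+4\kappa\sqrt q/k .
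\end{equation}

Let $\sigma_k$ be the average of $(z_xz_x^*)^{\otimes k}$ over $X$, and let
$S_k=-\tr(\sigma_k\log\sigma_k)$. The relative entropy
$\tr\sigma(\log\sigma-\log\tau)$ does not increase under a measurement
\cite{Lin75}. Apply this with $\sigma=\sigma_k$, $\tau=\sigma_{k-1}\otimes1$
and the measurement $\{\Pi^{(k)},1-\Pi^{(k)}\}$. Using \eqref{EqLocal}, we get
\[ S_k-S_{k-1}\le\log\tr\bigl(\Pi^{(k)}(\sigma_{k-1}\otimes1)\bigr)
   \le4\kappa\sqrt q/k\qquad(k\ge k_0). \]
Hence $S_k\le k_0\log(2q^3)+4\kappa\sqrt q\log k$ for all $k\ge1$.

On the other hand, $p_x$ is a Lipschitz function of $z_x$ that ignores its
phase. So $1-|\langle z_x,z_y\rangle|\gg\eps^2$ for $x\ne y$. With
$n=\#X\ge2$, some $k=O(\log n)$ then has $\tr\sigma_k^2\le2/n$, and
$S_k\ge-\log\tr\sigma_k^2\ge\log(n/2)$. Comparing the two bounds proves the
lemma.
\end{proof}

\begin{Lemma}
Proposition~\ref{PropNet} holds if $\dim V_x>s$ for all $x\in X$.
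\end{Lemma}

\begin{proof}
Extend $p$ linearly to operators by $p(ab^*)=p(a,b)$. Let $\tau_x'$ be the
projection onto $V_x$ divided by $\dim V_x$. Then
$\|\tau_x'\|_2^2\le1/s\le\eta$, and $|p(\tau_x')-p_x|\le\sqrt{2\eta}$ by
\eqref{EqDist}.

Decompose $\tau_x'$ along $V_0\oplus V_1$. For orthonormal $v_j\in V_0$ and
for $u_j\in V_1$, \eqref{EqSwap} gives
$|\sum p(v_j,u_j)|^2=\sum F_0\cdot\theta(u_j)$. So each off-diagonal block
contributes at most $\sqrt{2\eta}$ to $p(\tau_x')$. The block on $V_0$
contributes $\tr(\Pi_0\tau_x')(F_0-H)$. After splitting $X$ into $O(1)$
parts, we may assume that this varies by at most $\sqrt\eta$. With
$\tau_x=\Pi_1\tau_x'\Pi_1$ we then have
\[ |p_x-p^\circ-p(\tau_x)|\le6\sqrt\eta \]
for a fixed vector $p^\circ$.

For a nonempty subset $S\subset X$, let $\E_S$ denote the average over $S$.
Working on $V_1$, put $W_S=q^{-1}+\E_S\tau_x$ and $U(S)=\log\det(qW_S)$, so
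that $0\le U(S)\le q$. Let $\mu>0$, and choose $S$ to maximize
$\log\#S-\mu U(S)/q$. If $S$ is a singleton, then $\log\#X\le\mu$. It
therefore suffices to show that $\#S\ge2$ forces $\mu=O(\sqrt q\log^2q)$.

Write $W=W_S$ and $\tilde\tau_x=W^{-1/2}(\tau_x-\E_S\tau_x)W^{-1/2}$. For a
function $\varphi:S\to\{\pm1\}$ put $Z=\E_S\,\varphi(x)\tilde\tau_x$. Let
$S_\pm$ be the fibers of $\varphi$, with proportions $t_\pm$. The two
probability measures with densities $1\pm(\varphi-\E_S\varphi)/2$ are
mixtures of the uniform measures on $S_\pm$, and their average is uniform on
$S$. Concavity of $\log\det$ and the maximality of $S$ give
\[ U(S)+\tfrac12\log\det(1-Z^2/4)\ge\sum_\pm t_\pm U(S_\pm)
   \ge U(S)-\frac q\mu\log2 . \]
So $\|Z\|_2^2\le8q/\mu$. Take for $\varphi(x)$ the sign of
$\langle\zeta,p_x\rangle$, where $\zeta$ is a standard Gaussian vector in
$H^\perp$. The expectation of $\varphi(x)\zeta$ is a fixed positive multiple
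of $p_x$. Bessel's inequality for the coordinates of $\zeta$ now yields
\begin{equation}\label{EqCov}
 \|\E_S\,p_x\otimes\tilde\tau_x\|_2^2=O(q/\mu) .
\end{equation}

The eigenvalues of $W$ lie in $[1/q,2]$. Group them into $m=O(\log q)$ dyadic
intervals $(w_a/2,w_a]$, with total multiplicities $d_a$. Then
$\sum w_ad_a\le4$. Restrict $p$ to the $(a,b)$ block of operators. In an
orthonormal eigenbasis, its Gram matrix has entries
\[ \langle p(e_i,e_k),p(e_l,e_j)\rangle
   =\delta_{ik}\delta_{jl}-\langle e_i\wedge e_j,e_k\wedge e_l\rangle . \]
By Lemma~\ref{LemmaHS}, this matrix has Hilbert--Schmidt norm at most
$4\sqrt{d_ad_b}$.

On each block, discard the singular values of $p$ with square at most
$\lambda=\eta s/m^2$, and call the resulting linear map $p'$. Then
\[ |p(\tau_x)-p'(\tau_x)|\le m\sqrt\lambda\,\|\tau_x\|_2\le\sqrt\eta . \]
The remaining squared singular values on the $(a,b)$ block sum to at most
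$16d_ad_b/\lambda$. So the map $\tilde p(T)=p'(W^{1/2}TW^{1/2})$ satisfies
$\|\tilde p\|_2^2\le256/\lambda$. Also, $p_x$ lies within $\eps/4$ of
$\tilde p(\tilde\tau_x)$ plus a fixed vector.

If $\#S\ge2$, the variance $v$ of $p_x$ on $S$ is at least $\eps^2/4$. Taking
the covariance with $p_x$ and using \eqref{EqCov}, we get
\[ \eps^2/8\le v-\tfrac\eps4\sqrt v
   \le\|\tilde p\|_2\,\|\E_S\,p_x\otimes\tilde\tau_x\|_2
   =O\bigl(\sqrt{q/(\lambda\mu)}\bigr) . \]
Since $\lambda=\sqrt q/m^2$, this gives $\mu=O(\sqrt q\log^2q)$.
\end{proof}

It remains to combine the scales. Fix $H$. For a finite nonempty set $S$ of
pencils with distinct points $p_x$, let $\Delta(S)$ be the diameter of the
set of these points. Let $\nu(S)+1$ be the largest dimension of a subspace
$W\subset V$ such that every $p(a)$ with $0\ne a\in W$ lies within
$3\Delta(S)$ of that set. The span of a single pencil shows that
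$\nu(S)\ge1$, and clearly $\nu(S)\le q^3$.

\begin{Lemma}\label{LemmaAdd}
There is an absolute constant $0<\delta<1$ with the following property. Let
$S_1,S_2\subset S$, $x\in S_1$ and $y\in S_2$, with $R=|p_x-p_y|>0$. If
$\Delta(S_1),\Delta(S_2)\le\delta R$, then $\nu(S)\ge\nu(S_1)+\nu(S_2)$.
\end{Lemma}

\begin{proof}
Let $W_1,W_2$ be subspaces realizing $\nu(S_1),\nu(S_2)$. Their images under
$p$ lie within $4\delta R$ of $p_x$ and $p_y$, respectively. Put
$M=F_x\cdot F_y=R^2/2$. For unit vectors $a,a'\in W_1$ and $b,b'\in W_2$,
polarization of \eqref{EqDist} gives
\[ [a,a']\cdot[b,b']=M\bigl(\langle a,a'\rangle\langle b,b'\rangle
   +O(\delta)\bigr) . \]
Moreover, $a\wedge a'$, $a\wedge\alpha_x$ and $b\wedge\alpha_y$ have length
$O(\delta R)$, and all other wedges of these vectors have length $O(R)$.

Let $c_1\ge c_2$ be the two largest singular values of the inner product
between $W_1$ and $W_2$, with singular vectors $a_1,a_2$ and $b_1,b_2$. Put
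$D=[a_1,b_1]+[a_2,b_2]$. By \eqref{EqSwap}, each of $D\cdot F_x$,
$D\cdot F_y$ and $D^2$ is $O(\delta M)$, while
$D\cdot\bar D=-2M+O(\delta M)$. The vector
$F_x+F_y-\frac43\operatorname{Re}D$ therefore has square
$(\frac29+O(\delta))M>0$ and positive product with $F_x$. So its product with
$H$, which is $2-\frac43(c_1+c_2)$, is positive. Thus $c_2<3/4$.

For $a\in W_1\cap a_1^\perp$ and $b\in W_2$, it follows that
$|a+b|^2\ge(|a|^2+|b|^2)/4$. By \eqref{EqDist} and the triangle inequality,
\[ |a+b|\,|p(a+b)-p_x|\le4\delta R|a|+(1+4\delta)R|b|\le3R\,|a+b| . \]
Since $R\le\Delta(S)$, the subspace $(W_1\cap a_1^\perp)\oplus W_2$ proves
the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmPencils}]
Let $\#S\ge2$ and $R=\Delta(S)$. For some $x\in S$, put
$H'=(F_x+R^2H)/\sqrt{2R^2+R^4}$. Then $H'^2=1$, and $F_y\cdot H'\le2R$ for
all $y\in S$. By \eqref{EqDist}, passing from $H$ to $H'$ multiplies the
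distances within $S$ by at least $1/(2R)$. Proposition~\ref{PropNet}, applied
with $H'$, thus splits $S$ into at most $N_0=\exp(O(\sqrt q\log^2q))$ pieces
of diameter at most $\delta^2R/8$.

Now let $x$ belong to a piece with maximal $\nu$. Let $S^*$ be the union of
the pieces that come within $\delta R/8$ of $p_x$; its diameter is at most
$\delta R/2$. Some $y\in S$ has $|p_x-p_y|\ge R/2$. Lemma~\ref{LemmaAdd},
applied to $S^*$ and $\{y\}$, gives $\nu(S^*)\le\nu(S)-1$. Applied to the
piece containing $x$ and any piece $S'$ outside $S^*$, it gives
$\nu(S')\le\nu(S)/2$.

Let $n(k)$ be the supremum of $\#S$ over the sets with $\nu(S)\le k$. We have
shown that $n(1)\le1$ and $n(k)\le n(k-1)+N_0\,n(\lfloor k/2\rfloor)$. Hence
$n(k)\le(kN_0)^{\log_2k}$. Take $k=q^3$.
\end{proof}

\section{Proof of the main result}\label{SectProof}

Represent each class $\xi$ by a cocycle, and identify $C_\xi$ with $C$ over
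$\bar K$. The points of $C_\xi(K)$ then satisfy $P^\sigma=\xi_\sigma(P)$ for
all $\sigma$, so they have degree at most $\#\Gamma$. A point outside
$C^\triv$ determines the cocycle. By Northcott's theorem, only finitely many
twists have such a point with $\|P\|$ below a given bound.

Let $r<g$. If $D$ is a sum of more than $f_C(r)$ distinct points, then
$\dim\Omega(D)<g-r$. So $r+1$ of the points impose independent conditions on
the differentials. Part (1) of Theorem~\ref{ThmMain} now follows from
Theorem~\ref{ThmIndep}.

For part (2), suppose that infinitely many twists have $n$ distinct points
outside $C^\triv$ that generate a group of rank at most $r$. It suffices to
bound $n$. The tuples contain a prepared sequence. By
Corollary~\ref{CorLevels}, at the cost of a factor $r(r+1)/2$, we may assume
that there is only one level. We may also assume that the sequence is generic
in a subvariety $Y\subset C^n$. The projections $f_i:Y\to C$ are distinct and
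nonconstant.

Put $h=\|P_1\|^2$. The Gram matrix of the vectors $P_i/\sqrt h$ converges to
that of nonzero vectors $v_i\in\R^r$. For every real relation
$\sum c_iv_i=0$, the height of $L_c$ along the sequence is $o(h)$.

Call $i$ and $j$ \emph{dependent} if $(f_i,f_j)(Y)$ is a curve. This is an
equivalence relation. For a class $I$, the image $Y_I$ of $Y$ in $C^I$ is a
curve. If the relation $c$ is supported in $I$, then $L_c$ is not big on
$Y_I$. It therefore vanishes there as a form, which means that
$\sum c_if_i^*=0$. So the $f_i^*$ with $i\in I$ span a space of dimension at
most $r$.

Let $\Gamma_0$ be the stabilizer of $Y_I$ for the diagonal action of
$\Gamma$. The curve $Y_I/\Gamma_0$ is birational to the image of $Y_I$ in the
$K$-variety $C^I/\Gamma$, and our tuples give infinitely many $K$-points on
this image. By Faltings' theorem~\cite{Fal83}, its geometric genus is at most
one. Proposition~\ref{PropCurves}, applied to the normalization of $Y_I$,
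gives $\#I\le c(C)\,r^{\gamma_0}$.

At the cost of this second factor, keep one index from each class, and
replace $Y$ by its projection. We may assume that $n\ge2$, so that
$m=\dim Y\ge2$. We work on a resolution of $Y$. Let the rows of $\Lambda$
span the relations among the $v_i$, and put $L=L_\Lambda$. Let $A_i$ be the
pullback of the K\"ahler form of $\CL$ by $f_i$, and let $A=\sum A_i$. At a
general point of $Y$, the forms $\sum_ic_if_i^*\omega$, with $c$ a row of
$\Lambda$ and $\omega$ a regular differential on $C$, span a subspace $\CF$
of the cotangent space. Its dimension $e$ is the generic rank of $L$.

We claim that $f_i^*\omega\notin\CF$ at a general point, for every $i$ and
every $\omega\ne0$. Otherwise $L^e\wedge A_i=0$, and as $t\to0^+$ we have
\[ (L+tA)^{m-1}\cdot A_i=O(t^{m-e}),\qquad(L+tA)^m\gg t^{m-e} . \]
By Siu's criterion \cite[Thm.~2.2.15]{Laz04}, a difference $D-D'$ of nef
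classes is big if $D^m>m\,D^{m-1}\cdot D'$. So $L+tA-\eps A_i$ is big for a
fixed $\eps>0$ and all small $t>0$. Taking heights gives
$\eps|v_i|^2\le t\sum_j|v_j|^2$, which is false for small $t$. This proves
the claim. In particular $e<m$.

We now construct a Hodge datum. Put $\Psi=L^{e-1}\wedge A^{m-1-e}$ if
$e\ge1$, and $\Psi=A^{m-2}$ if $e=0$. Let $N$ be $H^{1,1}(Y,\R)$ modulo the
radical of the pairing $\int_Y\eta\wedge\eta'\wedge\Psi$. This pairing has at
most one positive eigenvalue: approximate $L$ and $A$ by ample rational
classes, and apply the Hodge index theorem on a complete intersection
surface. It is positive on $A$, so $N$ has the required signature.

Choose differentials $\omega_1,\omega_2$ on $C$ that are orthonormal for
$i\int_C\omega\wedge\bar\omega'$. Let $V$ be spanned by the forms
$f_j^*\omega_1$ and $f_j^*\omega_2$, and let $[a,b]$ be the class of
$i\,a\wedge\bar b$. Then $\theta(a)\cdot A>0$ for $a\ne0$. At each point,
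$\Psi$ is a sum of products $\prod_{j=1}^{m-2}i\,\zeta_j\wedge\bar\zeta_j$ of
covectors. So \eqref{EqDatum} holds with an integral over the forms
$\pi(a,b)=\det(a,b,\zeta_1,\dots,\zeta_{m-2})$, which have rank at most two.
By Carath\'eodory's theorem, the integral can be replaced by a finite sum.

Let $V_0$ be spanned by the forms $\sum_jc_jf_j^*\omega_1$ and
$\sum_jc_jf_j^*\omega_2$ for the rows $c$ of $\Lambda$. Its codimension in
$V$ is at most $2r$. Its elements lie in $\CF$ at a general point, so
$v\wedge v'\wedge\Psi=0$ and $\theta(v)\cdot\theta(v')=0$ for $v,v'\in V_0$.

Each pair $(f_j^*\omega_1,f_j^*\omega_2)$ is a pencil. For $j\ne k$, the
forms $f_j^*\omega_1$ and $f_k^*\omega_1$ are independent at a general point,
and by the claim their span meets $\CF$ in dimension at most one. If $e\ge1$,
they can therefore be extended to an independent system by $e-1$ elements of
$\CF$. In either case, the two fiber classes have positive product. Being
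null vectors, they are not proportional. Theorem~\ref{ThmPencils} with $q=2r$
now bounds the number of remaining indices.

Restoring the two factors, we find that the original $n$ satisfies
\[ n\le\frac{r(r+1)}2\cdot c(C)\,r^{\gamma_0}\cdot
   \exp\bigl(\gamma_1\sqrt{2r}\,\log^32r\bigr) . \]
This proves Theorem~\ref{ThmMain}. \qed

\end{document}
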